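\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\newcommand{\hh}{\mathbb{H}^{2}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\half}{{\textstyle{\frac{1}{2}}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Cheeger and Buser inequalities for resonances]{Cheeger and Buser inequalities for resonances of convex co-compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic surfaces, Resonances, Spectral gap, Cheeger constant, Patterson--Sullivan measure}

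\begin{abstract}
Let $X$ be a convex co-compact hyperbolic surface whose limit set has dimension $\delta$. We show that the resonances close to the line $\{\Re(s)=\delta\}$ behave like the small eigenvalues of a closed surface, even when $\delta\leq\half$. Suppose that the convex hull of the limit set grows at most like $Ae^{DR}$, with $D<2\delta$. Then, in a strip whose width depends only on $A$ and $2\delta-D$, all resonances are {\it real}, there are at most $-\chi(X)$ of them, and their distances to $\delta$ are comparable to the eigenvalues of a weighted Laplacian near the convex core. Cheeger and Buser inequalities for the resonance gap follow. Every surface satisfies the hypothesis, with the same constants for all its finite covers, and the threshold $2\delta$ is optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

The bottom of the spectrum of a closed hyperbolic surface can be read from its geometry. The first non-zero eigenvalue is controlled from both sides by an isoperimetric constant, by Cheeger \cite{Cheeger} and Buser \cite{Buser}. In finite covers it is governed by the Schreier graph, by Brooks \cite{Brooks} and Burger \cite{Burger}. The number of small eigenvalues is at most minus the Euler characteristic, by Otal and Rosas \cite{OR}. All these results rest on the min-max principle. We prove their analogs for resonances, which are the spectrum of a non self-adjoint problem.

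Let $X=\Gamma\backslash\hh$ be a non-elementary convex co-compact hyperbolic surface, orientable and of infinite area. Let $\Lambda$ be the limit set of $\Gamma$, $\delta\in(0,1)$ its dimension, and $\CC\subset\hh$ its convex hull. The surface is the union of the compact core $N=\Gamma\backslash\CC$ and of finitely many funnels. The resolvent
$$R(s)=(\Delta_X-s(1-s))^{-1}:C_0^\infty(X)\rightarrow C^\infty(X)$$
continues meromorphically to the plane \cite{MM}. Its poles are the {\it resonances}, and the multiplicity of a resonance is the rank of the residue. They lie in $\{\Re(s)\leq\delta\}$, and $\delta$ is one of them. The corresponding resonant state is Patterson's positive eigenfunction $\varphi$ \cite{Patterson}. We refer to \cite{Borthwick} for this background.

Resonances with $\Re(s)>\half$ come from $L^2$ eigenvalues, so they are real. If $\delta\leq\half$ there are no such eigenvalues, and much less is known. Naud \cite{Naud1} proved that $\delta$ is the only resonance in some strip, whose width depends on $X$. Bourgain and Dyatlov \cite{BD} found a strip depending only on $\delta$ which contains finitely many resonances. See \cite{DJ,CD,Soares2} for quantitative results of this type. They give no control on the finitely many exceptions, which decide the actual gap.

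More is known for the covers of one fixed surface. There is a uniform gap for families of congruence covers \cite{BGS,OW}, for random covers \cite{MN} (see also \cite{CMN}), and for covers whose Schreier graphs are two-sided expanders \cite{Soares1}. At high frequency there is a uniform gap for all covers \cite{MN}. For certain sequences of abelian covers, Naud \cite{Naud2}, following \cite{JNS}, showed that the resonances in a uniform strip are real. In the same paper he points to the description of the resonances near $\{\Re(s)=\delta\}$ as a basic open problem, and notes that no Cheeger or Buser inequality is known for them. This is the problem we address.

We need one geometric parameter. Given $A\geq1$ and $D\leq1$, we say that $X$ has {\it growth $(A,D)$} if every ball of radius $R\geq0$ in $\hh$ contains at most $Ae^{DR}$ points of $\CC$ at mutual distances $\geq1$. Orbits of $\Gamma$ grow like $e^{\delta R}$ \cite{Sullivan}. Hence necessarily $D\geq\delta$, and every $X$ has growth $(A,\delta)$ for some $A$. Growth does not change in finite covers.

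Let $N_1$ be the closed $1$-neighbourhood of $N$ in $X$, and set
$$\EE(f)=\int_{N_1}|\nabla f|^2\varphi^2,\qquad \MM(f)=\int_{N_1}|f|^2\varphi^2.$$
Let $0=\lambda_0<\lambda_1\leq\ldots$ be the min-max values of $\EE/\MM$ on $H^1(N_1)$. The {\it Cheeger constant} of $X$ is
$$h(X)=\inf_U\frac{\int_{\partial U\setminus\partial N_1}\varphi^2}{\int_U\varphi^2},$$
where $U\subset N_1$ runs over piecewise smooth open sets with $0<\int_U\varphi^2\leq\half\int_{N_1}\varphi^2$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Assume that $X$ has growth $(A,D)$ with $\eta:=2\delta-D>0$, and let
$$0<\epsilon\leq\exp\left(-(2A)^{C/\eta}\right).$$
\begin{enumerate}
\item All resonances in $\{\Re(s)>\delta-\epsilon\}$ are real, and are first order poles of the resolvent.
\item Counted with multiplicity, there are at most $-\chi(X)$ of them.
\item List them as $\delta=s_0\geq\ldots\geq s_m$, and set $s_k=\delta-\epsilon$ for $k>m$. Then for all $k\geq 0$,
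$$C^{-1}\min(\lambda_k,\epsilon)\leq\delta-s_k\leq CA\eta^{-3}\lambda_k.$$
\item The resonance gap satisfies the Cheeger and Buser inequalities
$$C^{-1}\min\left(h(X)^2,\epsilon\right)\leq\delta-s_1\leq CA\eta^{-3}h(X).$$
\end{enumerate}
\end{thm}

The constants depend neither on the topology of $X$ nor on the size of its core, and no covering structure is assumed. Every surface has growth $(A,1)$ with an absolute $A$. The condition $D<2\delta$ thus extends the classical condition $\delta>\half$, the growth of $\hh$ being replaced by that of $\CC$. For three-funnel surfaces and funneled tori, where $\chi(X)=-1$, the theorem says that $\delta$ is the only resonance in the strip.

For covers, Galois or not, we obtain the following description.

\begin{cor}\label{covers}
Fix $X$ and a finite symmetric generating set of $\Gamma$. There are $\epsilon,C_X>0$ such that the following holds for every connected cover $X'\rightarrow X$ of finite degree $n$. The resonances of $X'$ in $\{\Re(s)>\delta-\epsilon\}$ are real, there are at most $n$ of them, and with the above convention
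$$C_X^{-1}\lambda_k({\bf G})\leq\delta-s_k(X')\leq C_X\lambda_k({\bf G}),\qquad 0\leq k<n,$$
where $\lambda_k({\bf G})$ are the Laplace eigenvalues of the Schreier graph ${\bf G}$ of the cover.
\end{cor}

In particular a family of covers has a uniform resonance gap if and only if its graphs are expanders. The corollary contains both the reality statement of \cite{Naud2} and the uniform gap of \cite{Soares1}.

We do not expect our value of $\epsilon$ to be optimal. The threshold $2\delta$, however, cannot be improved.

\begin{thm}\label{sharp}
Let $0<D\leq1$ and $0<\delta_0\leq D/2$. There are a constant $A$ and surfaces $X_n$ of growth $(A,D)$ such that $\delta(X_n)\rightarrow\delta_0$, and $X_n$ has a non-real resonance which tends to $\delta_0$.
\end{thm}

As in \cite{Naud2}, the proof has a high and a low frequency part, which are stated in \S2. In \S3 we exclude resonances away from the real axis. The cancellation mechanism is Dolgopyat's \cite{Dolgopyat}, as in \cite{Naud1,DJ}. The difficulty is that our hypothesis gives no uniform doubling property for the Patterson--Sullivan measure. We view a resonant state as a martingale, and use an escape function to show that it charges the places where this measure branches both in the future and in the past.

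In \S4 we restore a min-max principle near $\delta$. We replace the funnels by their Dirichlet-to-Neumann maps, which gives a family of operators on $N$ that is self-adjoint for real $s$, and we show that it increases with $s$ on its low-lying states. The model is the Ihara--Bass formula for graphs and its use by Kotani and Sunada \cite{KS}. The condition $D<2\delta$ plays the role of the bubble condition for self-avoiding walks \cite{MS}. Theorem \ref{sharp} is proved in \S5.

\section{Conformal densities and reduction to two regimes}

\subsection{Conformal densities}
In \S\S2--4 the letter $C$ denotes absolute constants. Let $\beta_\xi(w,z)=\lim_{p\rightarrow\xi}(d(w,p)-d(z,p))$ be the Busemann cocycle. For $\xi,\zeta\in\partial\hh$, let $|\xi-\zeta|_z$ be the sine of half the angle which they subtend at $z$. It equals $1/\cosh$ of the distance from $z$ to the geodesic $(\zeta,\xi)$, and
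\begin{equation}\label{visual}
|\xi-\zeta|_w^2=e^{-\beta_\xi(w,z)-\beta_\zeta(w,z)}|\xi-\zeta|_z^2.
\end{equation}
A {\it conformal density of dimension $s$} is a family $(\omega_z)_{z\in\hh}$ of distributions on $\partial\hh$, supported in $\Lambda$, such that
$$\omega_w=e^{-s\beta_\xi(w,z)}\omega_z,\qquad\gamma_*\omega_z=\omega_{\gamma z}\quad(\gamma\in\Gamma).$$
If $s$ is a non-real resonance, there is a non-zero conformal density of dimension $s$, namely the boundary value of a resonant state. See \cite[Theorem 1.2 and its proof]{GHW}.

The Patterson--Sullivan density $(\mu_z)$ has dimension $\delta$ and consists of positive measures with support $\Lambda$. By definition $\varphi(z)=\mu_z(\Lambda)$, and $\Delta\varphi=\delta(1-\delta)\varphi$. Busemann functions are convex with unit gradient, so
\begin{equation}\label{harnack}
|\nabla\log\varphi|\leq1,\qquad{\rm Hess}\log\varphi\leq1.
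\end{equation}

\subsection{The high and low frequency results}
Until the end of \S4, $X$ satisfies the hypothesis of Theorem \ref{main}. Note that $\eta\leq\delta<1$.

\begin{propo}[High frequencies]\label{high}
Every resonance $\sigma+it$ with $\sigma>0$ and $t\neq0$ satisfies
$$\delta-\sigma\geq\min(|t|,1)^4\exp\left(-(2A)^{C/\eta}\right).$$
\end{propo}

\begin{propo}[Low frequencies]\label{low}
There is $r_0\geq\eta^3/(CA)$ such that all resonances with $\delta-r_0\leq\Re(s)\leq\delta$ and $|\Im(s)|\leq r_0$ are real first order poles. Listed with multiplicity as $s_0\geq s_1\geq\ldots$, they satisfy
$$C^{-1}\min(\lambda_k,1)\leq\delta-s_k\leq CA\eta^{-3}\lambda_k.$$
Moreover $s_k$ exists as soon as $CA\eta^{-3}\lambda_k\leq r_0$.
\end{propo}

\begin{propo}\label{euler}
We have $\lambda_{-\chi(X)}\geq\eta^3/(CA)$.
\end{propo}

Let us deduce Theorem \ref{main}. Both $A$ and $1/\eta$ are at most $(2A)^{1/\eta}$. So if the constant in the theorem is large, then $\epsilon<\min(r_0,\delta)$, and Proposition \ref{high} excludes resonances with $|t|\geq r_0$ from the strip. Statements (1) and (3) follow from Proposition \ref{low}. Its lower bound and Proposition \ref{euler} give (2).

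For (4), Cheeger's inequality $\lambda_1\geq h(X)^2/4$ holds for any weight. By (\ref{harnack}), the Bakry--\'Emery curvature of $(X,\varphi^2{\rm vol})$ is at least $-3$. As $N_1$ is convex, it is an ${\rm RCD}(-3,\infty)$ space of finite measure. Such spaces satisfy Buser's inequality $\lambda_1\leq C\max(h,h^2)$ \cite[Corollary 1.2]{DM}. The upper bound in (4) being trivial when $h(X)\geq1$, (4) follows from (3). $\square$

\subsection{Finite covers}
We now prove Corollary \ref{covers}, with constants depending on $X$. All covers share $\CC$, $\delta$ and $\varphi$, and $\varphi$ is bounded above and below on the $1$-neighbourhood $\CC_1$ of $\CC$. Theorem \ref{main} applies uniformly with $D=\delta$, and what remains is the usual discretization \cite{Brooks,Burger}.

Let $U$ be the intersection of $\CC_1$ with an open ball so large that the translates of $U$ cover $\CC_1$. A change of generators modifies each $\lambda_k({\bf G})$ by a bounded factor, so we may use the elements $\gamma$ such that $\gamma U$ meets $U$. Let $\EE_{\bf G}$ be the Dirichlet form of the graph. If $f$ is a function on $N_1(X')$, let $v$ be the vector of its means over the $n$ images of $U$. Poincar\'e's inequality gives $\EE_{\bf G}(v)\lesssim\EE(f)$ and $\MM(f)\lesssim\|v\|^2+\EE(f)$. Conversely, an equivariant partition of unity turns any $v$ into a function $f$ with $\EE(f)\lesssim\EE_{\bf G}(v)$ and $\|v\|^2\lesssim\MM(f)+\EE_{\bf G}(v)$. By min-max, $\min(\lambda_k(X'),1)$ is comparable to $\lambda_k({\bf G})$ for $k<n$, and $\lambda_n(X')\gtrsim1$. By Proposition \ref{low}, the last bound leaves at most $n$ resonances in the strip if $\epsilon$ is small. $\square$

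\section{High frequency analysis}

We prove Proposition \ref{high}. Fix a resonance $s=\sigma+it$ as in the statement, a non-zero conformal density $(\omega_z)$ of dimension $s$, and set $\alpha=\delta-\sigma\in[0,1)$.

Non-real resonances have $\sigma\leq\half$, so we may assume that $\delta\leq\half+\eta/4$. Then $D\leq1-\eta/2$. A disc of radius $R$ contains $e^R/C$ points at mutual distances $\geq1$. Therefore every point of $\CC$ is within $R_0$ of $\partial\CC$, where $e^{R_0}=(CA)^{2/\eta}$.

In this section $K$ denotes numbers between $1$ and $(2A)^{C/\eta}$ which {\it depend only on $A$ and $\eta$}, and may change from line to line. We write $a\asymp b$ if $a/K\leq b\leq Ka$, and $a\approx b$ if $|a-b|\leq\log K$.

\subsection{Coding by the spine}
We need a coding with controlled geometry. Divide $\CC$ into the convex Voronoi cells of its boundary geodesics. The points which lie in at least two cells form the {\it spine}, see \cite{BE}. It is a $\Gamma$-invariant graph with geodesic edges and no leaves. It is a tree, because $\CC$ retracts onto it along the perpendiculars to $\partial\CC$. Cut each edge of length $l$ into $\lceil l\rceil$ equal edges.

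For an oriented edge $e$, let $\bar e$ be its reverse and $z_e$ its midpoint. The {\it wall} $W_e$ is the union of the two shortest segments from $z_e$ to $\partial\CC$. It lies within $R_0$ of $z_e$, and the walls of distinct unoriented edges are disjoint. The wall $W_e$ separates $\CC$, and splits $\Lambda$ into the part $\Lambda_e$ ahead of $e$ and the part $\Lambda_{\bar e}$ behind it. These are open and closed in $\Lambda$, and lie in disjoint arcs. The set $\Lambda_e$ is the disjoint union of the $\Lambda_{e'}$, where $e'\neq\bar e$ follows $e$. All paths $(e_i)$ below are non-backtracking, and we write $z_i=z_{e_i}$, $W_i=W_{e_i}$ and $d_k=d(z_0,z_k)$.

\begin{lem}\label{geom}
\begin{enumerate}[(i)]
\item A ball of radius $R$ contains at most $Ke^{DR}$ points $z_e$.
\item If $i\leq j\leq k$ then $d(z_i,z_k)\approx d(z_i,z_j)+d(z_j,z_k)$. For $k\geq 0$ we have $k/K-1\leq d_k\leq k$.
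\item If $\zeta\in\Lambda_{\bar e}$ and $\xi\in\Lambda_e$ then $|\xi-\zeta|_{z_e}\asymp1$.
\item For $k\geq0$ and $\xi\in\Lambda_{e_k}$ we have $\beta_\xi(z_0,z_k)\approx d_k$. For the metric $|\cdot|_{z_0}$, the set $\Lambda_{e_k}$ has diameter at most $Ke^{-d_k}$, and is at distance at least $e^{-d_k}/K$ from the rest of $\Lambda$.
\end{enumerate}
\end{lem}

\noindent{\it Proof.} At most $Ce^{R_0}$ boundary geodesics come within $R_0+2$ of a point of $\CC$, since they cut off disjoint arcs of visual size at least $e^{-R_0}/C$. Before subdivision, an edge is determined by two boundary geodesics. So a unit ball contains at most $K$ midpoints, and (i) follows from the growth hypothesis.

The segment $[z_i,z_k]$ meets $W_j$, so it passes within $R_0$ of $z_j$. This gives the first part of (ii), and with (i) it gives $k+1\leq K(d_k+1)$. A geodesic joining $\Lambda_e$ to its complement in $\Lambda$ meets $W_e$, which gives (iii) and the last bound in (iv). The rest of (iv) holds because the rays from $z_0$ to $\Lambda_{e_k}$ meet $W_k$. $\square$

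\medskip
Let $\Sigma$ be the set of triples $x=(\zeta,e_0,\xi)$ with $\zeta\in\Lambda_{\bar e_0}$ and $\xi\in\Lambda_{e_0}$, modulo $\Gamma$. Such a triple is the same as a path $(e_i)_{i\in\mathbb Z}$ from $\zeta$ to $\xi$, and we let $S$ be the shift. By (\ref{visual}), the Bowen--Margulis measure $|\xi-\zeta|_z^{-2\delta}d\mu_z(\zeta)d\mu_z(\xi)$ does not depend on $z$. It induces a finite $S$-invariant measure on $\Sigma$, and all integrals in this section are taken with respect to it.

We write $\E$ for the conditional expectation given the {\it past} $(\zeta,e_0)$. Let $p_k(x)$ be the conditional probability, given the past, of the edge $e_k$ of $x$. Set $M(e)=\mu_{z_e}(\Lambda_e)$. By Lemma \ref{geom},
\begin{equation}\label{gibbs}
p_k\asymp e^{-\delta d_k}M(e_k)/M(e_0).
\end{equation}
Put $D'=D+\eta/2=2\delta-\eta/2$. The growth hypothesis will be used through the function
\begin{equation}\label{Hplus}
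H^+=\sum_{k\geq0}\frac{e^{-D'd_k}}{p_k}\geq1,\qquad\E H^+\leq\sum_ee^{-D'd(z_0,z_e)}\leq K.
\end{equation}

\subsection{The resonant state as a martingale}
Away from $\zeta$, define $\omega_{z,\zeta}=|\xi-\zeta|_z^{-2s}\omega_z$ and $\mu_{z,\zeta}=|\xi-\zeta|_z^{-2\delta}\mu_z$. By (\ref{visual}), moving $z$ to $w$ multiplies them by the constants $e^{s\beta_\zeta(w,z)}$ and $e^{\delta\beta_\zeta(w,z)}$. Set
$$F_k(x)=\frac{\omega_{z_0,\zeta}(\Lambda_{e_k})}{\mu_{z_0,\zeta}(\Lambda_{e_k})},\qquad f=F_0.$$
This makes sense because $\Lambda_{e_k}$ is open and closed in $\Lambda$. The function $f$ is continuous on the compact set $\Sigma$ and depends only on the past. Moreover
\begin{equation}\label{mart}
\E F_k=f,\qquad|F_k|\leq e^{\alpha k}|f\circ S^k|.
\end{equation}
Fix $\theta=1-1/K\geq\half$ such that $\Lambda_{e_k}$ always has diameter at most $K\theta^k$. The oscillation of the martingale is measured by
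$$V=\sum_{k\geq1}\theta^k\,\E|F_k-f|.$$
From now on, distances on $\partial\hh$ and Lipschitz constants on $\Lambda_{e_0}$ refer to $|\cdot|_{z_0}$.

\begin{lem}\label{test}
If $\psi$ is smooth near $\Lambda_{e_0}$, then
$$\left|\frac{\omega_{z_0,\zeta}({\bf 1}_{\Lambda_{e_0}}\psi)}{\mu_{z_0,\zeta}(\Lambda_{e_0})}-f\,\E\psi\right|\leq K\Lip(\psi)V.$$
\end{lem}

\noindent{\it Proof.} Let $\psi_k$ be the mean of $\psi$ on $\Lambda_{e_k}$ for $\mu_{z_0,\zeta}$. We first check that the quotient is the limit of $\E(\psi_kF_k)$. In this step only, constants may depend on $X$, $\omega$ and $\psi$. There are finitely many edges modulo $\Gamma$. So in the visual coordinate at $z_e$, the distributions ${\bf 1}_{\Lambda_e}\omega_{z_e,\zeta}$, $\zeta\in\Lambda_{\bar e}$, form a bounded family. In the visual coordinate at $z_k$, the function $\psi-\psi_k$ and its derivatives are $O(e^{-d_k})$ on a neighbourhood of $\Lambda_{e_k}$ of fixed size. Hence
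$$\omega_{z_0,\zeta}({\bf 1}_{\Lambda_{e_k}}(\psi-\psi_k))=O(e^{-(1+\sigma)d_k})=O(e^{(\alpha-1)d_k})\,\mu_{z_0,\zeta}(\Lambda_{e_k}).$$
The sum over all choices of $e_k$ tends to $0$, as claimed. Now $\psi_k$ and $F_k$ are martingales, so
$$\E(\psi_kF_k)-f\,\E\psi=\sum_{i=1}^k\E\big((\psi_i-\psi_{i-1})(F_i-f)\big),$$
and $|\psi_i-\psi_{i-1}|\leq K\theta^i\Lip(\psi)$. $\square$

\medskip
In particular $f$ is not identically zero, since otherwise $V$ and $\omega$ would vanish. We now compare two pasts $\zeta,\zeta'\in\Lambda_{\bar e_0}$. On $\Lambda_{e_0}$ we have $\omega_{z_0,\zeta'}=u^s\omega_{z_0,\zeta}$ and $\mu_{z_0,\zeta'}=u^\delta\mu_{z_0,\zeta}$, where
$$u(\xi)=\frac{|\xi-\zeta|^2}{|\xi-\zeta'|^2}\asymp1.$$
The pairs $\{\xi,\xi'\}\subset\Lambda_{e_0}$ and $\{\zeta,\zeta'\}$ lie in disjoint arcs, so Ptolemy's identity reads
$$\left|\sqrt{u(\xi)/u(\xi')}-1\right|=\frac{|\xi-\xi'||\zeta-\zeta'|}{|\xi-\zeta'||\xi'-\zeta|}.$$
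This gives the non-integrability estimate
\begin{equation}\label{uni}
|\log u(\xi)-\log u(\xi')|\asymp|\xi-\xi'||\zeta-\zeta'|.
\end{equation}

\begin{lem}\label{two}
Let $x,x'$ have pasts $(\zeta,e_0)$ and $(\zeta',e_0)$, with $|t||\zeta-\zeta'|\leq K$. Let $\Var(v)$ be the variance of $v=u^{s-\delta}$ given the past of $x$. Then
$$|f(x')|\leq K(|f(x)|+V(x)),\qquad|f(x)|\Var(v)\leq K(V(x)+V(x')).$$
\end{lem}

\noindent{\it Proof.} By (\ref{uni}), $u^s$, $u^{\pm\delta}$ and $v$ are bounded by $K$ and $K$-Lipschitz. Let $\psi$ have the same properties. Apply Lemma \ref{test} to $\psi$ at $x'$ and to $\psi u^s$ at $x$. With expectations taken at $x$, we get
$$|f(x')\E(\psi u^\delta)-f(x)\E(\psi u^s)|\leq K(V(x)+V(x')).$$
For $\psi=1$ the term $V(x')$ is absent, and we obtain the first bound. The choice $\psi=u^{-\delta}\,\overline{(v-\E v)}$ gives the second. $\square$

\subsection{Weighted $L^2$ estimates}
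Let $L\geq1+\log(1+|t|)$ and $\kappa>0$ be parameters. The constants $K$ will not depend on them. Let $j=j(x)<0$ be the largest negative index such that $\dist(W_j,W_0)\geq L$. Then $d(z_j,z_0)\approx L$. Let $\GG$ be the $\sigma$-algebra generated by $j$ and the edges $e_i$, $i\geq j$.

The index $j$ is a stopping time for the reversed path. So given $\GG$, the point $\zeta$ is distributed on $\Lambda_{\bar e_j}$ according to $\mu_{z_j,\xi}$. Let $H^-(x)$ be the value of $H^+$ at the reversed path $(\xi,\bar e_j,\zeta)$. By (\ref{Hplus}), its conditional expectation given $\GG$ is at most $K$.

Our escape function is the weight
$$w(x)=\left(\frac{M(e_0)}{M(\bar e_j)}\right)^\kappa.$$
It takes finitely many values, depends only on the past, and is also $\GG$-measurable. We normalize $\omega$ so that $\rho=|f|^2w$ has integral $1$.

Let us compute how $w$ varies along an orbit. Set $j_k=k+j(S^kx)$ for $k\geq0$. The distance between two walls of a path does not decrease when their indices move apart, so $j_0\leq j_k\leq k$. Lemma \ref{geom} gives $d(z_{j_0},z_{j_k})\approx d_k$. Let $q_k(x)$ be the conditional probability, given $S^{-k}\GG$, of the edge $e_{j_0}$ of $x$. By (\ref{gibbs}), applied to the path and to its reverse,
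$$y_k:=\frac{M(e_0)}{M(e_k)}\asymp\frac{e^{-\delta d_k}}{p_k},\qquad y'_k:=\frac{M(\bar e_{j_k})}{M(\bar e_{j_0})}\asymp\frac{e^{-\delta d_k}}{q_k},\qquad\frac{w}{w\circ S^k}=(y_ky_k')^\kappa.$$
By the definition of $H^\pm$,
\begin{equation}\label{pq}
1/p_k\leq e^{D'd_k}H^+,\qquad1/q_k\leq Ke^{D'd_k}H^-\circ S^k.
\end{equation}
In particular
\begin{equation}\label{yy}
e^{-k}/K\leq y_k\leq Ke^kH^+,\qquad e^{-k}/K\leq y_k'\leq Ke^kH^-\circ S^k.
\end{equation}

The next lemma says that the martingale is almost constant when $\alpha$ is small.

\begin{lem}\label{energy}
If $\alpha\leq\kappa\leq1/K$ for a large enough $K$, then
$$\int\rho H^\pm\leq K,\qquad\int V^2w\leq K\kappa.$$
\end{lem}

\noindent{\it Proof.} The bound for $H^+$ follows from (\ref{Hplus}). Set $a=\int\rho H^-$, which is finite and at least $1$. Fix $k\geq1$ and write $y=y_k^\kappa$. By (\ref{mart}), (\ref{yy}), invariance and Jensen's inequality,
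\begin{equation}\label{jensen}
\begin{split}
\E y&\leq(Ke^k)^\kappa,\\
\int|F_k|^2\frac wy&\leq e^{2\alpha k}\int(\rho\circ S^k)(y_k')^\kappa\leq(Ke^{3k}a)^\kappa.
\end{split}
\end{equation}
Cauchy--Schwarz gives $\int(\E|F_k|)^2w\leq(Ke^{4k}a)^\kappa$. We may assume that $e^{2\kappa}\leq\theta^{-1/2}$, so summing over $k$ yields $\int V^2w\leq Ka^\kappa$.

Two points in the same atom of $\GG$ have $|\zeta-\zeta'|\leq Ke^{-L}$. By Lemma \ref{two}, the supremum of $|f|^2$ on an atom is at most $K$ times the infimum of $|f|^2+V^2$. Conditioning on $\GG$ we get
$$a\leq K\int(|f|^2+V^2)w\leq Ka^\kappa.$$
As $\kappa\leq\half$, this proves $a\leq K$.

For the last bound, the martingale property gives
$$\E\frac{|F_k-yf|^2}{y}=\E\frac{|F_k|^2}{y}-2|f|^2+|f|^2\E y.$$
By (\ref{jensen}), the integral of this quantity against $w$ is at most $2(Ke^{3k})^\kappa-2\leq K\kappa ke^{3\kappa k}$. Also $y\geq1-\kappa\log(Ke^k)$, so
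$$\E|y-1|=\E y-1+2\E(1-y)_+\leq K\kappa ke^{\kappa k}.$$
Write $|F_k-f|\leq|F_k-yf|+|f||y-1|$ and use Cauchy--Schwarz on the first term. We obtain $\int(\E|F_k-f|)^2w\leq K\kappa k^2e^{4\kappa k}$, and we sum over $k$ by Minkowski's inequality. $\square$

\medskip
We now show that $\rho$ charges the paths which branch at both ends.

\begin{lem}\label{branch}
There is an integer $1\leq T\leq K$, depending only on $A$ and $\eta$, with the following property. If $\alpha T\leq\kappa\leq e^{-2T}/K$ for a large enough $K$, then the set
$$\Omega=\{p_T\leq\half,\ q_T\leq\half,\ w\leq2\,w\circ S^T\}$$
satisfies $\int_\Omega\rho\geq e^{-2T}/K$.
\end{lem}

\noindent{\it Proof.} Write $Y=y_Ty'_T$ and $g=(\rho\cdot\rho\circ S^T)^{1/2}$, so that $\int g\leq1$. By (\ref{mart}),
$$1=\int F_T\bar fw\leq e^{\alpha T}\int gY^{\kappa/2}.$$
By concavity, $Y^{\kappa/2}\leq1-2\kappa+2\kappa Y^{1/4}$. Since $e^{-\alpha T}\geq1-\kappa$, we deduce that
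$$\int gY^{1/4}\geq\half.$$
Let $\Omega'=\{p_T\leq\half,\ q_T\leq\half\}$. We have $Y\asymp e^{-2\delta d_T}/(p_Tq_T)$ and $2\delta-D'=\eta/2$. So by (\ref{pq}),
$$Y\leq Ke^{-\eta d_T/2}(H^++H^-\circ S^T)\quad\text{outside }\Omega'.$$
By Cauchy--Schwarz and Lemma \ref{energy}, the integral of $gY^{1/4}$ outside $\Omega'$ is at most $Ke^{-T/K}$. We fix $T$ so that this is at most $1/4$. Then $\int_{\Omega'}gY^{1/4}\geq1/4$.

On the other hand (\ref{yy}) gives
$$\int gY^{1/2}\leq Ke^T\Big(\int\rho H^+\Big)^{1/2}\Big(\int\rho H^-\Big)^{1/2}\leq Ke^T.$$
By Cauchy--Schwarz, $\int_{\Omega'}g\geq e^{-T}/K$. On $\Omega'\setminus\Omega$ we have $Y>2^{1/\kappa}$, so this set contributes at most $2^{-1/(2\kappa)}Ke^T\leq K\kappa e^T$. Hence $\int_\Omega g\geq e^{-T}/K$. Finally $\int_\Omega\rho\geq(\int_\Omega g)^2$. $\square$

\subsection{Proof of Proposition \ref{high}}
Let $t_*=\min(|t|,1)$. With $T$ as above, we take
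$$L=T+\log(K_1(1+|t|)),\qquad\kappa=t_*^4e^{-14T}/K_2,$$
where first $K_1$ and then $K_2$ are chosen large, of the same type as $K$. We assume that $\alpha T\leq\kappa$ and look for a contradiction.

Let $\pi(x)$ be the conditional probability of $\{p_T\leq\half\}$ given the past. Since $\rho$ depends only on the past, $\int_{\Omega\cap\{\pi<\tau\}}\rho\leq\tau$ for any $\tau>0$. By Lemma \ref{branch}, we can choose $\tau=e^{-2T}/K$ so that
\begin{equation}\label{mass}
\int_{\Omega\cap\{\pi\geq\tau\}}\rho\geq\tau.
\end{equation}

Fix $x\in\Omega$ with $\pi(x)\geq\tau$, and draw $x'$ at random in its atom of $S^{-T}\GG$. As $L>T$ we have $j_T<0$, so $x$ and $x'$ share the edge $e_0$. Since $q_T(x)\leq\half$, with probability at least $\half$ the point $\zeta'$ is not in $\Lambda_{\bar e_{j_0}}$. On this event Lemma \ref{geom} gives
$$e^{-L}/K\leq|\zeta-\zeta'|\leq Ke^{T-L}.$$
By (\ref{uni}) and the choice of $K_1$, the argument $t\log u$ of $v=u^{s-\delta}$ varies by at most $1$ on $\Lambda_{e_0}$. As $|v|\asymp1$, it follows that
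$$|v(\xi)-v(\xi')|\geq K^{-1}t_*e^{-T}|\xi-\xi'|.$$
Given the past of $x$, two independent futures $\xi,\xi'$ have different edges $e_T$ with probability $\E(1-p_T)\geq\tau/2$. In that case $|\xi-\xi'|\geq e^{-T}/K$. Therefore $\Var(v)\geq\tau t_*^2e^{-4T}/K$, and Lemma \ref{two} gives
$$|f(x)|^2\leq Kt_*^{-4}e^{12T}\left(V(x)^2+V(x')^2\right).$$
We average over $x'$, multiply by $w(x)\leq2w(S^Tx)$, and integrate over $x$. The weight $w\circ S^T$ is constant on the atoms of $S^{-T}\GG$, and $w\circ S^T\leq(Ke^{2T})^\kappa w\leq2w$ by (\ref{yy}). So (\ref{mass}) and Lemma \ref{energy} give
$$\tau\leq Kt_*^{-4}e^{12T}\int V^2\,(w\circ S^T)\leq Kt_*^{-4}e^{12T}\kappa.$$
This is false if $K_2$ is large. Hence $\alpha>\kappa/T$, which is the desired bound. $\square$

\section{Resonances close to the point $\delta$}

\subsection{An operator pencil on the core}
Each funnel has coordinates $(r,\theta)$, $r\geq0$, with metric $dr^2+\cosh^2(r)d\theta^2$. For $\Re(s)>0$, its Dirichlet resolvent $R_F(s)$ is holomorphic. Smooth boundary data have a unique {\it outgoing} extension, that is, a solution of $\Delta u=s(1-s)u$ which is $e^{-sr}$ times a smooth function of $(e^{-2r},\theta)$. See \cite[Chapter 5]{Borthwick}.

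The outgoing solution with frequency $k$ is $e^{ik\theta}(\cosh r)^{-1/2}{\rm P}^{1/2-s}_{-1/2+ik}(\tanh r)$. The values at $0$ of this Legendre function and of its derivative show that the Dirichlet-to-Neumann map $\mathcal N_s:u\mapsto-\partial_ru$ is the Fourier multiplier
$$\mathcal N_s(k)=2\,\frac{\Gamma(\frac{s+1+ik}2)\Gamma(\frac{s+1-ik}2)}{\Gamma(\frac{s+ik}2)\Gamma(\frac{s-ik}2)}.$$
By Stirling's formula, $\mathcal N_s(k)-|k|$ is bounded for $k\in\mathbb R$ and $s$ in any compact subset of $\{\Re(s)>-1\}$.

Let $\nu$ be the sum of the area measure on $N$ and the length measure on $\partial N$. We use the same letter for its lift to $\CC$, and $\|\cdot\|$ denotes the norm of $L^2(\nu)$. The form
$$q_s(u)=\int_N\left(|\nabla u|^2+s(s-1)|u|^2\right)+\int_{\partial N}(\mathcal N_su)\bar u,\qquad u\in H^1(N),$$
defines an operator $Q_s$ on $L^2(\nu)$. It is the sum of a fixed self-adjoint operator with compact resolvent and of a bounded holomorphic family, and it is self-adjoint for real $s$. By Cauchy's estimates there is an {\it absolute} constant $C_0\geq1$ such that
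\begin{equation}\label{C0}
\|Q_s'\|,\ \|Q_s''\|,\ \|Q_s'''\|\leq C_0\qquad(0\leq\Re(s)\leq2,\ |\Im(s)|\leq1).
\end{equation}
Let $P(s)u$ be equal to $u$ on $N$, and to its outgoing extension in the funnels. For $\Re(s)>1$, Green's formula gives
\begin{equation}\label{krein}
R(s)=R_F(s)+P(s)Q_s^{-1}P(s)^t,
\end{equation}
where $t$ denotes the transpose and $Q_s^{-1}$ acts from the dual of $H^1(N)$ to $H^1(N)$. By the analytic Fredholm theorem this persists for $\Re(s)>0$. In particular $Q_s$ has a kernel at each resonance.

\subsection{Positivity to the right of $\delta$}
The Green function of $\hh$ is, with $d=d(z,w)$,
$$g_s(z,w)=\frac1{2\pi}\int_d^\infty\frac{e^{-(s-1/2)l}\,dl}{\sqrt{2\cosh l-2\cosh d}}.$$
For $0<s\leq2$ it satisfies $0<g_s\leq Cs^{-1}e^{-sd}(1+\log^+(1/d))$.

\begin{lem}\label{bubble}
There is $B=CA\eta^{-3}\geq1$ such that for $\delta<s\leq\delta+1$ we have $Q_s\geq(s-\delta)/B$, and the kernel $g_s$ defines an operator of norm at most $B$ on $L^2(\CC,\nu)$.
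\end{lem}

\noindent{\it Proof.} Let $z\in\CC$, $\xi\in\Lambda$ and $D/2\leq b\leq\delta$. Suppose that $w$ is at distance $r$ from the ray $[z,\xi)$, and that its nearest point on the ray is at distance $l$ from $z$. Then $d(z,w)\geq l+r-C$ and $\beta_\xi(w,z)\geq r-l-C$. By convexity of $\CC$, a ball of radius $\varrho\leq1$ has $\nu$-measure at most $C\varrho$. So the logarithmic singularity is harmless, and the points for which $l$ and $r$ lie in given unit intervals have measure at most $CAe^{Dr}$. Since $s\geq\eta$ and $s+b-D\geq\eta/2$,
$$\int_\CC g_s(z,w)e^{-b\beta_\xi(w,z)}d\nu(w)\leq\frac{CA}{\eta}\sum_{l,r\geq0}e^{-(s-b)l-(s+b-D)r}\leq\frac{CA}{\eta^2(s-b)}.$$
Taking $b=D/2$, Schur's test gives the second claim.

Now take $b=\delta$ and integrate against $d\mu_z(\xi)$. We get $G_s\varphi\leq B(s-\delta)^{-1}\varphi$, where $G_s$ is the operator on $L^2(N,\nu)$ with kernel $\sum_\gamma g_s(z,\gamma w)$. Hence $\|G_s\|\leq B/(s-\delta)$. For $\Re(s)>1$ we have $G_s=Q_s^{-1}$, since both operators send $F$ to the restriction to $N$ of the $H^1(X)$ solution of $(\Delta-s(1-s))u=F\nu$. As $G_s$ is holomorphic for $\Re(s)>\delta$, the identity holds there too. Finally $Q_{\delta+1}$ is positive, and the lowest eigenvalue of $Q_s$ is continuous and does not vanish on $(\delta,\delta+1]$. It is therefore at least $\|G_s\|^{-1}$. $\square$

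\subsection{Comparison with the weighted Laplacian}
For real $s$, let $E_0(s)\leq E_1(s)\leq\ldots$ be the eigenvalues of $Q_s$. By Lemma \ref{bubble}, $E_k(\delta)\geq0$.

\begin{lem}\label{ground}
For $f\in C^\infty(N_1)$ we have
\begin{equation}\label{comp}
q_\delta(\varphi f)\leq C\EE(f),\qquad\MM(f)\leq C(\|\varphi f\|^2+\EE(f)).
\end{equation}
Moreover, $\min(E_k(\delta),1)$ and $\min(\lambda_k,1)$ are comparable up to an absolute constant.
\end{lem}

\noindent{\it Proof.} Lift a funnel to the quadrant of points $e^\theta(\tanh r+i/\cosh r)$, so that $\Lambda\subset[-\infty,0]$. There $\varphi$ is a positive superposition of the functions
$$\left(\frac{e^\theta}{(e^{2\theta}+\xi^2)\cosh r+2|\xi|e^\theta\sinh r}\right)^\delta.$$
So $\varphi$ is outgoing and decreasing in $r$, and $e^{\delta r}\varphi$ has a positive limit.

Let $u\in C^\infty(N)$ and $f_0=P(\delta)u/\varphi$. In the funnels ${\rm div}(\varphi^2\nabla f_0)=0$, and $f_0$ is a smooth function of $(e^{-2r},\theta)$. The flux $\varphi^2\partial_rf_0\cosh r$ therefore tends to $0$ at infinity. Integrate by parts in $N$ and in the funnels. The two boundary terms $\int_{\partial N}|f_0|^2\varphi\,\partial_r\varphi$ cancel, and
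\begin{equation}\label{gst}
q_\delta(u)=\int_X|\nabla f_0|^2\varphi^2.
\end{equation}
By the same decay of the flux, $f_0$ minimizes this integral among the bounded locally Lipschitz extensions of $u/\varphi$.

Given $f\in C^\infty(N_1)$, extend $f|_N$ to the funnels by $f(1-e^{-r},\theta)$. Since $\varphi(r,\theta)\leq\varphi(1-e^{-r},\theta)$, a change of variables bounds the energy of this extension by $C\EE(f)$. This is the first inequality in (\ref{comp}). Integrating along the segments $0\leq r\leq1$ and using (\ref{harnack}) gives the second one, and also $\|\varphi f\|^2\leq C(\MM(f)+\EE(f))$, for all $f\in H^1(N_1)$.

By min-max, (\ref{comp}) gives $E_k(\delta)\leq C\lambda_k$ whenever $\lambda_k\leq1/C$. Since $\EE(f_0)\leq q_\delta(u)$ by (\ref{gst}), we get in the same way $\lambda_k\leq CE_k(\delta)$ whenever $E_k(\delta)\leq1/C$. $\square$

\subsection{Proof of Proposition \ref{low}}
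Set $a=1/(4C_0B)$ and $r_0=a/4$, so that $r_0<\delta$. For $\sigma\in[\delta-r_0,\delta]$, Taylor's formula and Lemma \ref{bubble} give the key inequality
\begin{equation}\label{mourre}
Q_\sigma+aQ'_\sigma\geq Q_{\sigma+a}-C_0a^2\geq\frac{3a}{4B}-\frac a{4B}=\frac a{2B}.
\end{equation}

Suppose that $Q_{\sigma+it}u=0$, with $\|u\|=1$ and $0<|t|\leq r_0$. The holomorphic function $p(s)=q_s(u)$ is real on the real axis and vanishes at $\sigma+it$. Take the real and imaginary parts of its Taylor expansion at $\sigma$. By (\ref{C0}), both $|p(\sigma)|$ and $|p'(\sigma)|$ are at most $C_0t^2$. Then (\ref{mourre}) gives $2C_0t^2\geq a/(2B)=2C_0a^2$, which is false. So the resonances in the rectangle are real.

By (\ref{mourre}), $Q_\sigma'$ is positive definite on $\ker Q_\sigma$. Taking the Schur complement on this kernel, we see that $Q_s^{-1}$ has at most a first order pole at $\sigma$, with residue $\sum u_i\otimes u_i$ for some real basis $(u_i)$ of the kernel. By (\ref{krein}), the residue of $R(s)$ is $\sum P(\sigma)u_i\otimes P(\sigma)u_i$. The multiplicity of $\sigma$ is thus the number of indices $k$ such that $E_k(\sigma)=0$.

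It remains to locate these zeros. For $\delta-r_0\leq\sigma-x\leq\sigma\leq\delta$, (\ref{mourre}) gives
$$Q_{\sigma-x}\leq Q_\sigma-xQ_\sigma'+C_0x^2\leq\Big(1+\frac xa\Big)Q_\sigma-\frac x{4B}.$$
By min-max and (\ref{C0}),
$$E_k(\sigma)-C_0x\leq E_k(\sigma-x)\leq\Big(1+\frac xa\Big)E_k(\sigma)-\frac x{4B}.$$
So $E_k$ is negative to the left of any of its zeros, and has at most one zero in $[\delta-r_0,\delta]$. As the $E_k$ are ordered and non-negative at $\delta$, this zero is $s_k$. Taking $\sigma=\delta$, we see that it exists if $8BE_k(\delta)\leq r_0$, and that whenever it exists
$$E_k(\delta)/C_0\leq\delta-s_k\leq8BE_k(\delta).$$
Lemma \ref{ground} concludes the proof. $\square$

\subsection{Proof of Proposition \ref{euler}}
We first show that smooth compactly supported functions on $\CC_1$ satisfy
\begin{equation}\label{hardy}
\MM(f)\leq CB\,\EE(f),
\end{equation}
the integrals being taken over $\CC_1$. The group $\Gamma$ is free, so it has a decreasing sequence of finite index normal subgroups $\Gamma_n$ with trivial intersection. For large $n$ the support of $f$ embeds in $\Gamma_n\backslash\hh$. On this surface, with $u=\varphi f$ and $\delta<s\leq\delta+1$, Cauchy--Schwarz and (\ref{comp}) give
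$$\|u\|^4\leq q_s(u)\langle Q_s^{-1}u,u\rangle\leq C\big(\EE(f)+(s-\delta)\|u\|^2\big)\langle G_su,u\rangle.$$
As $n\rightarrow\infty$, only the term $\gamma=1$ survives in $\langle G_su,u\rangle$, and it is at most $B\|u\|^2$ by Lemma \ref{bubble}. Letting $s\rightarrow\delta$ and using (\ref{comp}) again, we obtain (\ref{hardy}).

The same inequality holds on $N_1$ if $f$ is supported in a disc or an annulus of $X$. Indeed $f$ lifts either to a compactly supported function on $\CC_1$, or to a periodic function supported at bounded distance from the axis of an element of $\Gamma$. In the second case we cut it off after $n$ periods, divide by $n$, and let $n\rightarrow\infty$.

We now use the theorem of Ballmann, Matthiesen and Mondal, in the form given at the end of the introduction of \cite{BMM}. Let $\Delta+W$ be a Schr\"odinger operator with smooth potential and Dirichlet conditions on a compact orientable surface with $\chi<0$. If it is at least $c$ on functions supported in any disc or annulus, then it has at most $-\chi$ eigenvalues $\leq c$.

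Let $N_2$ be the closed $2$-neighbourhood of $N$. Give it the weight $\varphi^2\psi(r)$, where $\psi$ is smooth, positive, non-increasing, and equal to $1$ on $N_1$. The weighted Laplacian is conjugate to a Schr\"odinger operator by a multiplication. For $1\leq r\leq2$,
$$\psi(r)|f(r,\theta)|^2\leq2|f(r-1,\theta)|^2+2\int_{r-1}^r\psi\,|\partial_rf|^2.$$
So the hypothesis of the theorem holds with $c=1/(CB)$, independently of $\psi$. The Dirichlet eigenvalue of index $-\chi(X)$, counting from $0$, is therefore at least $c$. Extend the first $1-\chi(X)$ eigenfunctions of $\EE/\MM$ to smooth functions vanishing on $\partial N_2$, use them as test functions, and let $\psi$ tend to ${\bf 1}_{N_1}$. We get $\lambda_{-\chi(X)}\geq c$. $\square$

\section{Optimality of the growth condition}

We prove Theorem \ref{sharp}. Our constant $A$ will depend only on $D$, so by a diagonal argument we may assume that $2\delta_0<D$.

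Fix an Ahlfors $D$-regular compact set $E\subset[0,1]$. For small $a>0$, choose points $x_1,\ldots,x_n\in E$ at mutual distances $\geq a$, with $n$ even and comparable to $a^{-D}$. An interval of length $l\geq a$ contains $O((l/a)^D)$ of them. Set $\varrho=n^{-1/(2\delta_0)}$. Because $2\delta_0<D$, the ratio $\varrho/a$ tends to $0$ like a power of $a$. Pair the indices by an involution $j\mapsto j'$ without fixed points, and set
$$\gamma_j(z)=x_{j'}-\frac{\varrho^2}{z-x_j}.$$
These maps generate a Schottky group $\Gamma$, whose discs $\mathcal D_j$ have centres $x_j$ and radius $\varrho$. The limit set is within $\varrho/2$ of the centres. We let $a\rightarrow0$.

\subsection{Growth}
Here constants depend only on $E$. Let $\Pi$ be the part of $\CC$ outside the discs, whose translates tile $\CC$. It is contained in $\{x+iy:\dist(x,E)\leq Cy\}$. Counting at each dyadic height, the regularity of $E$ shows that a ball of radius $R$ contains $O(e^{DR})$ points of $\Pi$ at mutual distances $\geq1$.

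The side $\CC\cap\partial\mathcal D_j$ is at bounded distance from $w_j=x_j+i\varrho$, and $\gamma_jw_j=w_{j'}$. For $z=x+iy$ we have $e^{-d(z,w_j)}\leq C\varrho/|x-x_j|$. So if we omit the index for which $x_j$ is nearest to $x$,
$${\sum_j}'e^{-Dd(z,w_j)}\leq C(\varrho/a)^D\log(1/a)=:\vartheta,\qquad\vartheta\rightarrow0.$$
Let $\mathcal W$ be the union of the orbits of the $w_j$. Along a geodesic of $\CC$, distances add up with a bounded error for each side which is crossed. Hence for $z\in\Pi$ and small $a$,
$$\sum_{w\in\mathcal W}e^{-Dd(z,w)}\leq C\sum_{k\geq0}(C\vartheta)^k\leq C.$$
If a tile is entered from $z$ near $w\in\mathcal W$, its intersection with $B(z,R)$ lies in $B(w,R-d(z,w)+C)$. Summing over the tiles gives the bound $Ae^{DR}$ for balls centred in $\CC$. The general case follows by projecting the centre to $\CC$.

\subsection{A non-real resonance}
Constants may now depend on $\delta_0$. On bounded holomorphic functions on $\bigcup\mathcal D_i$, consider the transfer operator
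$$\mathcal L_sF(z)=\sum_{j\neq i}\gamma_j'(z)^sF(\gamma_jz),\qquad z\in\mathcal D_i.$$
If $1$ is an eigenvalue of $\mathcal L_s$ and $\Re(s)>0$, then $s$ is a zero of the Selberg zeta function, hence a resonance \cite{PP,Borthwick}. For $z\in\mathcal D_i$ we have $|\gamma_jz-x_{j'}|\leq2\varrho^2/a$. So for $s$ in a fixed small disc around $\delta_0$,
$$n^{-1}\varrho^{-2s}\mathcal L_s=\mathcal A_s+O(\varrho/a),\qquad\mathcal A_sF|_{\mathcal D_i}=\frac1n\sum_{j\neq i}|x_i-x_j|^{-2s}F(x_{j'}).$$
The family $\mathcal A_s$ is uniformly bounded there, since $2\Re(s)<D$.

The operator $\mathcal A_{\delta_0}$ is given by a non-negative matrix. Its entries are at least $1/n$, except for one in each row, and its Perron eigenvalue lies in $[\half,C]$. Let $v$ be the Perron vector with mean $1$. H\"older's inequality with an exponent $p>1$ such that $2\delta_0p<D$ gives $\max v\leq C(\max v)^{1/p}$. So $v\leq C$, and then $v\geq1/C$ by the eigenvalue equation. Conjugating by $v$ we obtain a multiple of a stochastic matrix in which any two rows share mass at least $1/C$. Such a matrix contracts oscillations by a fixed factor. The Perron eigenvalue is therefore simple and isolated, with resolvent bounds uniform in $a$.

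By analytic perturbation theory, on a smaller fixed disc $n^{-1}\varrho^{-2s}\mathcal L_s$ has an eigenvalue $e^{g(s)}$, where $g$ is holomorphic and uniformly bounded. Put $R=-2\log\varrho$, so that $n\varrho^{2s}=e^{-R(s-\delta_0)}$. Fix an integer $k$, independent of $a$, with $2\pi k>\sup|g|$. By Rouch\'e's theorem the equation
$$R(s-\delta_0)=g(s)+2i\pi k$$
has a solution $s=\delta_0+O(1/R)$. It is a resonance, and it is not real. In particular $\delta(\Gamma)\geq\delta_0-C/R$. Since $\|\mathcal L_{\delta_0+C/R}\|<1$ for large $C$, we also have $\delta(\Gamma)\leq\delta_0+C/R$. As $R\rightarrow\infty$, the proof is complete. $\square$

\begin{thebibliography}{99}
\bibitem{BMM} W. Ballmann, H. Matthiesen and S. Mondal, Small eigenvalues of surfaces of finite type, {\it Compos. Math.} 153 (2017); arXiv:1506.06541.
\bibitem{Borthwick} D. Borthwick, {\it Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.
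\bibitem{BD} J. Bourgain and S. Dyatlov, Fourier dimension and spectral gaps for hyperbolic surfaces, {\it Geom. Funct. Anal.} 27 (2017).
\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Generalization of Selberg's $3/16$ theorem and affine sieve, {\it Acta Math.} 207 (2011).
\bibitem{BE} B. Bowditch and D. Epstein, Natural triangulations associated to a surface, {\it Topology} 27 (1988).
\bibitem{Brooks} R. Brooks, The spectral geometry of a tower of coverings, {\it J. Differential Geom.} 23 (1986).
\bibitem{Burger} M. Burger, Spectre du Laplacien, graphes et topologie de Fell, {\it Comment. Math. Helv.} 63 (1988).
\bibitem{Buser} P. Buser, A note on the isoperimetric constant, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 15 (1982).
\bibitem{CMN} I. Calder\'on, M. Magee and F. Naud, Spectral gap for random Schottky surfaces, arXiv:2407.21506.
\bibitem{Cheeger} J. Cheeger, A lower bound for the smallest eigenvalue of the Laplacian, in {\it Problems in analysis}, Princeton Univ. Press, 1970.
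\bibitem{CD} A. Cohen and S. Dyatlov, A $1/40$ spectral gap for surfaces with $\delta=1/2$, arXiv:2609.30261.
\bibitem{DM} N. De Ponti and A. Mondino, Sharp Cheeger--Buser type inequalities in ${\rm RCD}(K,\infty)$ spaces, {\it J. Geom. Anal.} 31 (2021).
\bibitem{Dolgopyat} D. Dolgopyat, On decay of correlations in Anosov flows, {\it Ann. of Math.} 147 (1998).
\bibitem{DJ} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal uncertainty principle, {\it Anal. PDE} 11 (2018).
\bibitem{GHW} C. Guillarmou, J. Hilgert and T. Weich, Classical and quantum resonances for hyperbolic surfaces, {\it Math. Ann.} 370 (2018); arXiv:1605.08801.
\bibitem{JNS} D. Jakobson, F. Naud and L. Soares, Large degree covers and sharp resonances of hyperbolic surfaces, {\it Ann. Inst. Fourier} 70 (2020).
\bibitem{KS} M. Kotani and T. Sunada, Zeta functions of finite graphs, {\it J. Math. Sci. Univ. Tokyo} 7 (2000).
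\bibitem{MS} N. Madras and G. Slade, {\it The self-avoiding walk}, Birkh\"auser, 1993.
\bibitem{MN} M. Magee and F. Naud, Explicit spectral gaps for random covers of Riemann surfaces, {\it Publ. Math. IH\'ES} 132 (2020).
\bibitem{MM} R. Mazzeo and R. Melrose, Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature, {\it J. Funct. Anal.} 75 (1987).
\bibitem{Naud1} F. Naud, Expanding maps on Cantor sets and analytic continuation of zeta functions, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 38 (2005).
\bibitem{Naud2} F. Naud, Spectral gaps and abelian covers of convex co-compact surfaces, arXiv:1803.03446.
\bibitem{OW} H. Oh and D. Winter, Uniform exponential mixing and resonance free regions for convex cocompact congruence subgroups of ${\rm SL}_2(\mathbb Z)$, {\it J. Amer. Math. Soc.} 29 (2016).
\bibitem{OR} J.-P. Otal and E. Rosas, Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$, {\it Duke Math. J.} 150 (2009).
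\bibitem{Patterson} S. J. Patterson, The limit set of a Fuchsian group, {\it Acta Math.} 136 (1976).
\bibitem{PP} S. J. Patterson and P. Perry, The divisor of Selberg's zeta function for Kleinian groups, {\it Duke Math. J.} 106 (2001).
\bibitem{Soares1} L. Soares, Uniform resonance free regions for convex cocompact hyperbolic surfaces and expanders, arXiv:2101.05757.
\bibitem{Soares2} L. Soares, Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay, arXiv:2610.17276.
\bibitem{Sullivan} D. Sullivan, The density at infinity of a discrete group of hyperbolic motions, {\it Publ. Math. IH\'ES} 50 (1979).
\end{thebibliography}
\end{document}
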